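\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Refl}{Refl}
\newcommand{\ZFC}{{\rm ZFC}}
\newcommand{\GCH}{{\rm GCH}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title[Reflection and the chromatic number]{Simultaneous stationary reflection and compactness for the chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{chromatic number, compactness, stationary reflection, large cardinals}
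\subjclass[2020]{03E05, 03E55, 05C63}

\begin{abstract}
We prove in \ZFC{} that, for every uncountable $\kappa$ below the first weakly Mahlo cardinal, there is an uncountably chromatic graph whose subgraphs of size less than $\kappa$ are all countably chromatic. Under \CH, and under a much weaker hypothesis on the continuum, such a graph exists for a given uncountable $\kappa$ if and only if $\kappa$ is not $\omega_1$-strongly compact.
\end{abstract}
\maketitle

\section{Introduction}

A compactness principle asserts that a structure inherits some property from its small substructures. Such principles follow from large cardinals, and they are usually refuted by building a counterexample along a square sequence or a non-reflecting stationary set. These tools can be taken away. Hayut and Lambie-Hanson \cite{HLH} show that simultaneous stationary reflection rules out even wide square sequences, and they discuss models in which it holds at $\aleph_2$, at $\aleph_{\omega+1}$, and at the least inaccessible cardinal. One then wants to know which counterexamples disappear along with the squares. Magidor and Shelah \cite{MS} proved that almost free non-free groups can disappear at $\aleph_{\omega^2+1}$. Here we take up the corresponding problem for the chromatic number of graphs, which goes back to Erd\H{o}s and Hajnal, and obtain the opposite answer. Under a mild hypothesis on the continuum, compactness for countable chromatic number is itself a large cardinal property.

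Undefined terms are as in \cite{Jech}. For regular $\lambda$, we write $S^\lambda_\nu$ and $S^\lambda_{>\omega}$ for the sets of ordinals below $\lambda$ of cofinality $\nu$ and of uncountable cofinality. Filters are proper, and $\F^+$ is the collection of sets meeting every member of the filter $\F$. For uncountable $\kappa$, we let $\st(\kappa)$ be the least size of a stationary subset of $[\kappa]^\omega$. Thus $\kappa\leq\st(\kappa)\leq\kappa^{\aleph_0}$. It is well known that $\st(\aleph_n)=\aleph_n$ for $1\leq n<\omega$. (For the inductive step, take the union of small stationary subsets of $[\alpha]^\omega$ over $\omega_n\leq\alpha<\omega_{n+1}$.)

By the theorem of de Bruijn and Erd\H{o}s \cite{dBE}, if $k$ is finite and every finite subgraph of a graph can be properly colored with $k$ colors, then so can the whole graph. We are concerned with the analogue for $\aleph_0$ colors.

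\begin{defn}
A graph is \emph{countably chromatic} if there is a map from its vertices to $\omega$ that gives different values to adjacent vertices. For an uncountable cardinal $\kappa$, a \emph{$\kappa$-counterexample} is a graph that is not countably chromatic, although all of its subgraphs with fewer than $\kappa$ vertices are.
\end{defn}

The following large cardinal notion is studied by Bagaria and Magidor in \cite{BM}, where several equivalent definitions can be found.

\begin{defn}
An uncountable cardinal $\kappa$ is \emph{$\omega_1$-strongly compact} if, for every set $I$, there is a countably complete fine ultrafilter on $\mathcal{P}_\kappa(I)$.
\end{defn}

The usual ultrafilter proof of the de Bruijn--Erd\H{o}s theorem shows that there is no $\kappa$-counterexample when $\kappa$ is $\omega_1$-strongly compact. The first result in the other direction uses shift graphs.

\begin{thm}\cite{EH}
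For $1\leq n<\omega$, there is a $\beth_n^+$-counterexample of size $\beth_n^+$.
\end{thm}

Erd\H{o}s and Hajnal asked what happens at larger cardinals. They also introduced the graph of eventually different functions from $\omega_2$ to $\omega$, which Todorcevic \cite{Tod97} showed to be uncountably chromatic in \ZFC. Counterexamples have since been obtained from non-reflecting stationary sets \cite{Tod83,Sh1006} and from square principles \cite{Sh347,LHR}. In particular, if $V=L$, then there is a $\kappa$-counterexample of size $\kappa$ for every regular uncountable $\kappa$ that is not weakly compact \cite{Sh347}. At singular cardinals, the existence of $\kappa$-counterexamples of size $\kappa$ was shown to be consistent in \cite{Kom,Sh347}.

The furthest-reaching \ZFC{} constructions known to us are those of Shelah \cite{Sh1006,Sh1018}, which start from almost free families and apply, for instance, to $\aleph_{\omega\cdot n+1}$. By \cite{MS}, such families consistently fail to exist at $\aleph_{\omega^2+1}$, and consistently fail to exist above the first fixed point of the aleph function. Lambie-Hanson and Rinot \cite{LHR} proved that counterexamples are \emph{compatible} with many strong reflection principles. This leaves open whether counterexamples can be eliminated at an accessible cardinal. For uncountably many colors, they can be.

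\begin{thm}\cite{Sh347}\label{thm:shelah}
Relative to a supercompact cardinal, it is consistent with \GCH{} that, for $1\leq n<\omega$, a graph of size $\aleph_{\omega+1}$ has chromatic number at most $\aleph_n$ whenever all of its subgraphs of size less than $\aleph_\omega$ do.
\end{thm}

To state our results, we need a strong form of simultaneous reflection.

\begin{defn}
Let $\lambda>\omega_1$ be regular.
\begin{enumerate}
\item A set $E\subseteq\lambda$ \emph{reflects at} $\zeta\in S^\lambda_{>\omega}$ if $E\cap\zeta$ is stationary in $\zeta$. For stationary $S\subseteq\lambda$, $\Refl({<}\mu,S)$ says that any fewer than $\mu$ stationary subsets of $S$ reflect at a common point.
\item $\lambda$ is \emph{diagonally reflecting} if, for every sequence $\langle E_i\mid i<\lambda\rangle$ of stationary subsets of $S^\lambda_{>\omega}$, there is $\zeta\in S^\lambda_{>\omega}$ such that $E_i$ reflects at $\zeta$ for all $i<\zeta$.
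\end{enumerate}
\end{defn}

Clause (2) is the principle $\mathsf{OSR}(S^\lambda_{>\omega})$ of \cite{FLH}, which generalizes a principle of Larson \cite{Lar}. A diagonally reflecting cardinal is weakly Mahlo, and it is weakly compact in $L$ (Lemma~\ref{lem:mahlo}).

\begin{thm}\label{thm:A}
Suppose that $\kappa$ is an uncountable cardinal and no cardinal ${\leq}\kappa$ is diagonally reflecting. Then there is a $\kappa$-counterexample of size at most $\st(\kappa)$.
\end{thm}

Hence, in \ZFC, $\kappa$-counterexamples exist for all uncountable $\kappa$ below the first weakly Mahlo cardinal. They can be taken to have size exactly $\kappa$ if $\kappa<\aleph_\omega$ or $\kappa^{\aleph_0}=\kappa$. Under \GCH, this covers both $\aleph_{\omega^2+1}$ and the singular cardinal $\aleph_{\omega_1}$.

Our main theorem shows that the behavior of reflection up to the continuum already controls all larger cardinals.

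\begin{thm}\label{thm:B}
Suppose that no cardinal ${\leq}2^{\aleph_0}$ is diagonally reflecting. Then the following are equivalent for every uncountable cardinal $\kappa$.
\begin{enumerate}
\item Every graph whose subgraphs of size less than $\kappa$ are countably chromatic is itself countably chromatic.
\item $\kappa$ is $\omega_1$-strongly compact.
\end{enumerate}
\end{thm}

For example, if \CH{} holds and there are no measurable cardinals, then there are $\kappa$-counterexamples for every uncountable $\kappa$. The proof also has a local version.

\begin{thm}\label{thm:C}
Suppose that no cardinal ${\leq}2^{\aleph_0}$ is diagonally reflecting, that $\kappa=\kappa^{<\kappa}$ is uncountable, and that there is no measurable cardinal below $\kappa$. Then there is a $\kappa$-counterexample of size $\kappa$ if and only if $\kappa$ is not weakly compact.
\end{thm}

By Theorem~\ref{thm:shelah}, the restriction to countably many colors is essential. Some of our ingredients are classical. The graphs we use are variants of the graph of eventually different functions from \cite{EH}. The study of the least ordinal added to a countable Skolem hull is familiar from work on Chang's Conjecture and J\'onsson algebras (see \cite{FM,ShCA}). The ultrafilter argument that ends the proof of Theorem~\ref{thm:ultra} follows the pattern of \cite{BMR}.

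In Section~\ref{sec:prelim}, we define the graphs and prove some combinatorial lemmas. Section~\ref{sec:zfc} contains the proofs of Theorems~\ref{thm:A}, \ref{thm:B}, and \ref{thm:C}. In Section~\ref{sec:con}, we show that the reflection hypothesis cannot simply be removed from Theorems~\ref{thm:A} and \ref{thm:C}, or from the ultrafilter theorem behind Theorem~\ref{thm:B}. Some questions are collected in Section~\ref{sec:q}.

\section{Combinatorial preliminaries}\label{sec:prelim}

\subsection{Graphs of functions}

All of our counterexamples have the following form.

\begin{defn}
Suppose that $\F$ is a filter on a set $\Gamma$ and $X\subseteq{}^\Gamma\omega$. Then $G(X,\F)$ is the graph with vertex set $X$ in which $x$ and $y$ are adjacent if and only if $\{\gamma\in\Gamma\mid x(\gamma)\neq y(\gamma)\}\in\F$.
\end{defn}

\begin{lem}\label{lem:small}
Suppose that $\kappa$ is uncountable and any fewer than $\kappa$ members of $\F$ have a common point. Then every subgraph of $G(X,\F)$ with fewer than $\kappa$ vertices is countably chromatic.
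\end{lem}

\begin{proof}
The subgraph has fewer than $\kappa$ edges, so there is $\gamma\in\Gamma$ such that $x(\gamma)\neq y(\gamma)$ for each of its edges $\{x,y\}$. Color $x$ by $x(\gamma)$.
\end{proof}

If two functions receive the same color in a proper coloring of $G(X,\F)$, then they agree on a set in $\F^+$. We will need to know that they agree on one of finitely many values specified in advance. This can be arranged by enlarging the graph.

Fix distinct $r_\xi\in{}^\omega2$ for $\xi<\omega_1$ and a bijection $\pi\colon{}^{<\omega}2\to\omega$. For $x\in{}^\Gamma\omega$ and $\xi<\omega_1$, define $x^\xi\in{}^\Gamma\omega$ by
\[
x^\xi(\gamma)=\pi(r_\xi\restriction x(\gamma)).
\]
For $X\subseteq{}^\Gamma\omega$, let $X^*=\{x^\xi\mid x\in X,\ \xi<\omega_1\}$.

\begin{lem}\label{lem:decode}
Suppose that $G(X^*,\F)$ is countably chromatic. Then there is $c\colon X\to\omega$ such that, whenever $x,y\in X$ and $c(x)=c(y)=m$, there is $j<m$ with $x^{-1}\{j\}\cap y^{-1}\{j\}\in\F^+$.
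\end{lem}

\begin{proof}
Let $f\colon X^*\to\omega$ be a proper coloring. For $x\in X$, choose $\xi\neq\xi'$ such that $f(x^\xi)=f(x^{\xi'})$. Call this color $k$, choose $n$ such that $r_\xi\restriction n\neq r_{\xi'}\restriction n$, and put $c(x)=2^k3^n$.

Suppose that $c(y)=c(x)$. Then there is $\eta<\omega_1$ with $f(y^\eta)=k$. Exchanging $\xi$ and $\xi'$ if necessary, we may assume that $r_\xi\restriction n\neq r_\eta\restriction n$. Since $f(x^\xi)=f(y^\eta)$, the set $A=\{\gamma\mid x^\xi(\gamma)=y^\eta(\gamma)\}$ is in $\F^+$. For $\gamma\in A$ we have $r_\xi\restriction x(\gamma)=r_\eta\restriction y(\gamma)$, and hence $x(\gamma)=y(\gamma)<n$. So $A$ is covered by the finitely many sets $x^{-1}\{j\}\cap y^{-1}\{j\}$ with $j<n$, and one of them is in $\F^+$.
\end{proof}

\subsection{Diagonal reflection}

The next lemma shows how weak our hypotheses are. We refer to \cite{HLH} for the principles $\square(\lambda,{<}\mu)$, which play no role in the later proofs.

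\begin{lem}\label{lem:mahlo}
Suppose that $\lambda$ is diagonally reflecting. Then $\Refl({<}\lambda,S^\lambda_{>\omega})$ holds and $\lambda$ is weakly Mahlo. Moreover, $\square(\lambda,{<}\mu)$ fails for all $\mu<\lambda$, and $\lambda$ is weakly compact in $L$.
\end{lem}

\begin{proof}
Suppose that $0<\mu<\lambda$ and that $S_i\subseteq S^\lambda_{>\omega}$ is stationary for $i<\mu$. Put $E_i=S_i\setminus\mu$ for $i<\mu$, and $E_i=E_0$ for $\mu\leq i<\lambda$. A diagonal reflection point for this sequence lies above $\mu$, so every $S_i$ reflects there.

Recall that $S^\lambda_{\cf(\zeta)}$ never reflects at $\zeta$. Hence the sets $S^\lambda_\nu$, for regular uncountable $\nu<\lambda$, have no common reflection point. There must then be $\lambda$ many such $\nu$, so $\lambda$ is weakly inaccessible. Given a club $D\subseteq\lambda$, put $E_i=D\cap S^\lambda_i$ if $i$ is a regular uncountable cardinal, and $E_i=D\cap S^\lambda_{\omega_1}$ otherwise. A diagonal reflection point for this sequence is a regular cardinal in $D$. So $\lambda$ is weakly Mahlo.

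By \cite[Theorem 2.13]{HLH}, if $\mu<\lambda$ and $\Refl({<}\mu,S)$ holds for a stationary set $S\subseteq\lambda$ of ordinals of cofinality at least $\mu$, then $\square(\lambda,{<}\mu)$ fails. This applies here for every $\mu<\lambda$. Finally, the failure of $\square(\lambda)$ implies that $\lambda$ is weakly compact in $L$ \cite{Tod87}.
\end{proof}

\subsection{Families of countable sets}

We will use the following $\Delta$-system-like lemma, which deals with finitely many regular cardinals at once.

\begin{lem}\label{lem:select}
Suppose that $\theta$ is an uncountable cardinal and $S\subseteq[\theta]^\omega$ is stationary. Let $r<\omega$, let $\omega_1=\lambda_0<\lambda_1\leq\dots\leq\lambda_r\leq\theta$ be regular cardinals, and let $E_k\subseteq S^{\lambda_k}_{>\omega}$ be stationary for $1\leq k\leq r$. Then there are $a_\alpha\in S$ for $\alpha<\omega_1$, and $\xi_k<\lambda_k$ for $1\leq k\leq r$, such that:
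\begin{enumerate}
\item for $k\leq r$, the ordinals $\sup(a_\alpha\cap\lambda_k)$, $\alpha<\omega_1$, are pairwise distinct;
\item for $1\leq k\leq r$ and $\alpha<\omega_1$, $\min(a_\alpha\setminus\xi_k)\in E_k$;
\item for $1\leq k\leq r$, the sets $a_\alpha\cap[\xi_k,\lambda_k)$, $\alpha<\omega_1$, are pairwise disjoint.
\end{enumerate}
\end{lem}

\begin{proof}
Put $E_0=\omega_1$. Call a strictly increasing sequence $\langle\beta_0,\dots,\beta_l\rangle$, where $l\leq r$, \emph{admissible} if $\beta_k\in E_k$ for all $k\leq l$, and $\beta_k>\lambda_{k-1}$ whenever $1\leq k\leq l$ and $\lambda_{k-1}<\lambda_k$. For each admissible $\vec\beta$ of length $r+1$, choose $a(\vec\beta)\in S$ containing all of its entries. With the convention $\beta_{r+1}=\lambda_r$, put
\begin{align*}
u_k(\vec\beta)&=\sup(a(\vec\beta)\cap\beta_k) &&(1\leq k\leq r),\\
v_k(\vec\beta)&=\sup(a(\vec\beta)\cap\lambda_k\cap\beta_{k+1}) &&(k\leq r).
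\end{align*}
Then $u_k<\beta_k$, since $\cf(\beta_k)>\omega$, and $\beta_k\leq v_k<\lambda_k$. We also have $v_k<\beta_{k+1}$. Indeed, if $k<r$ and $\lambda_k=\lambda_{k+1}$, then $v_k=u_{k+1}$, and otherwise $v_k<\lambda_k\leq\beta_{k+1}$. Thus, for $1\leq k\leq r$, all entries of the tuple
\[
w_k=\langle u_1,\dots,u_k,v_0,\dots,v_{k-1}\rangle
\]
are less than $\beta_k$.

By downward recursion on $k=r,\dots,1$, we choose for every admissible $s$ of length $k$ a stationary set $E(s)\subseteq E_k$ with two properties. First, $s^\frown\langle\beta\rangle$ is admissible for all $\beta\in E(s)$. Second, $w_k$ is constant on the set of $\vec\beta$ extending $s$ that satisfy $\beta_l\in E(\vec\beta\restriction l)$ for $k\leq l\leq r$. To do this, note that $s^\frown\langle\beta\rangle$ is admissible for all large $\beta\in E_k$. For each such $\beta$, the tuple $w_k$ has a single value on the relevant extensions of $s^\frown\langle\beta\rangle$. This is trivial if $k=r$, and otherwise it holds because $w_k$ is a subtuple of $w_{k+1}$. The value is a finite tuple of ordinals below $\beta$, so Fodor's Lemma provides $E(s)$.

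Put $E(\emptyset)=\omega_1$, and from now on consider only sequences $\vec\beta$ such that $\beta_k\in E(\vec\beta\restriction k)$ for all $k$. For these, $u_k$ depends only on $\vec\beta\restriction k$, and $v_k$ depends only on $\vec\beta\restriction(k+1)$.

We build such sequences $\vec\beta^\alpha$, for $\alpha<\omega_1$, one coordinate at a time. Write $u^\alpha_k$ and $v^\alpha_k$ for the associated values. Suppose that $\vec\beta^\alpha\restriction k$ has been chosen for every $\alpha$. If $k\geq1$, then all of the $u^\alpha_k$ are already determined, and since $\lambda_k>\omega_1$ we can choose $\xi_k<\lambda_k$ greater than each of them. If $k=0$, put $\xi_0=0$. By recursion on $\alpha<\omega_1$, choose $\beta^\alpha_k\in E(\vec\beta^\alpha\restriction k)$ greater than $\xi_k$ and greater than $v^{\alpha'}_k$ for all $\alpha'<\alpha$. At the end, put $a_\alpha=a(\vec\beta^\alpha)$.

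For $k\geq1$ we have $u^\alpha_k<\xi_k<\beta^\alpha_k$, so $\min(a_\alpha\setminus\xi_k)=\beta^\alpha_k$. This gives (2). Let $I^\alpha_k=[\beta^\alpha_k,v^\alpha_k]$. For fixed $k$, these intervals are pairwise disjoint by construction. If $k<l$ and $\lambda_k=\lambda_l$, then for all $\alpha$ and $\alpha'$,
\[
v^\alpha_k=u^\alpha_{k+1}<\xi_{k+1}<\beta^{\alpha'}_l,
\]
so $I^\alpha_k$ and $I^{\alpha'}_l$ are disjoint as well. The set $a_\alpha\cap[\xi_k,\lambda_k)$ is covered by the intervals $I^\alpha_l$ with $l\geq k$ and $\lambda_l=\lambda_k$, which gives (3). Finally, if $l$ is greatest with $\lambda_l=\lambda_k$, then $\sup(a_\alpha\cap\lambda_k)=v^\alpha_l\in I^\alpha_l$, which gives (1).
\end{proof}

\section{ZFC results}\label{sec:zfc}

\subsection{Counterexamples from the failure of reflection}

We first construct a family of countable partitions to which Lemma~\ref{lem:decode} can be applied. Each partition is indexed by a countable set $a$, and the piece containing $\nu$ records the first way in which adjoining $\nu$ enlarges $a$.

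\begin{thm}\label{thm:partitions}
Suppose that $\theta$ is an uncountable cardinal and no cardinal ${\leq}\theta$ is diagonally reflecting. Then there are a club $\mathcal{C}\subseteq[\theta]^\omega$ and functions $p_a\colon\theta\to\omega$, for $a\in\mathcal{C}$, with the following property. For every stationary $S\subseteq\mathcal{C}$ and every $m<\omega$, there is a sequence $\langle a_\alpha\mid\alpha<\omega_1\rangle$ of members of $S$ such that, for each $j<m$, one of the following holds.
\begin{enumerate}
\item The sets $p_{a_\alpha}^{-1}\{j\}$, $\alpha<\omega_1$, are pairwise disjoint.
\item There is $\nu<\theta$ such that $p_{a_\alpha}^{-1}\{j\}\subseteq\{\nu\}$ for all $\alpha<\omega_1$.
\end{enumerate}
\end{thm}

\begin{proof}
For each regular $\lambda$ with $\omega_1<\lambda\leq\theta$, fix a sequence $\langle E^\lambda_i\mid i<\lambda\rangle$ witnessing that $\lambda$ is not diagonally reflecting. For $\zeta\in S^\lambda_{>\omega}$, fix $i^\lambda(\zeta)<\zeta$ and a club $C^\lambda_\zeta\subseteq\zeta$ disjoint from $E^\lambda_{i^\lambda(\zeta)}$. Let $\chi$ be a large regular cardinal. Expand $(H(\chi),\in)$ by a well-ordering and by constants for $\theta$ and for the maps $(\lambda,\zeta)\mapsto i^\lambda(\zeta)$ and $(\lambda,\zeta)\mapsto C^\lambda_\zeta$. Write $\Sk(a)$ for the Skolem hull of $a$ in this structure, and let
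\[
\mathcal{C}=\{a\in[\theta]^\omega\mid\Sk(a)\cap\theta=a\}.
\]

Fix $a\in\mathcal{C}$ and $\nu\in\theta\setminus a$. Put
\[
b=\Sk(a\cup\{\nu\})\cap\theta,\qquad \zeta=\min(b\setminus a),\qquad \lambda=\min((a\cup\{\theta\})\setminus\zeta).
\]
Then $\omega\leq\zeta<\lambda$ and $b\cap\zeta=a\cap\zeta=a\cap\lambda$.

\begin{claim}\label{claim:first}
$\lambda$ is a regular uncountable cardinal and $\zeta$ is a limit ordinal. If $\cf(\zeta)=\omega$, then $\zeta=\sup(a\cap\lambda)$.
\end{claim}

\begin{proof}
Suppose that $\cf(\lambda)<\lambda$, allowing the case $\cf(\lambda)=1$. Then $\cf(\lambda)\in a\cap\lambda\subseteq\zeta$. Let $h\in\Sk(a)$ be a cofinal map from $\cf(\lambda)$ to $\lambda$. The least $\xi$ with $h(\xi)\geq\zeta$ belongs to $b\cap\zeta$, and hence to $a$. Then $h(\xi)\in a\cap[\zeta,\lambda)$, which is impossible. So $\lambda$ is regular, and it is greater than $\omega$.

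If $\zeta$ were a successor, then its predecessor would be in $b\cap\zeta\subseteq a$, and so $\zeta$ would be in $a$. If $\cf(\zeta)=\omega$, then $b\cap\zeta$ is cofinal in $\zeta$ by elementarity, which gives the last assertion.
\end{proof}

Since $\zeta\in\Sk(a\cup\{\nu\})$, we can choose a function $t\colon\theta\to\theta$ in $\Sk(a)$ with $t(\nu)=\zeta$. We define the \emph{label} of $(a,\nu)$ to be
\[
\begin{cases}
\langle t,\lambda\rangle & \text{if }\cf(\zeta)=\omega,\\
\langle t,\lambda,i^\lambda(\zeta)\rangle & \text{if }\cf(\zeta)>\omega.
\end{cases}
\]
In the second case $\lambda>\omega_1$ and $i^\lambda(\zeta)\in b\cap\zeta\subseteq a$. So in both cases the label belongs to $\Sk(a)$.

\begin{claim}\label{claim:gap}
Suppose that $(a,\nu)$ has label $\langle t,\lambda,i\rangle$, and that $\xi<\lambda$ satisfies $\min(a\setminus\xi)\in E^\lambda_i$. Then $\min(C^\lambda_{t(\nu)}\setminus\xi)\in a\cap[\xi,\lambda)$.
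\end{claim}

\begin{proof}
Let $C=C^\lambda_\zeta$ and $\beta=\min(a\setminus\xi)$. Then $C\in\Sk(a\cup\{\nu\})$ and $\beta\in a\cap\lambda\subseteq\zeta$. Since $C$ is closed and misses $E^\lambda_i$, we have $\sup(C\cap\beta)<\beta$. Both $\sup(C\cap\beta)$ and $\min(C\setminus\beta)$ are in $b\cap\zeta$, and hence in $a$. As $a\cap[\xi,\beta)=\emptyset$, it follows that $\sup(C\cap\beta)<\xi$. Therefore $\min(C\setminus\xi)=\min(C\setminus\beta)\in a\cap[\xi,\lambda)$.
\end{proof}

For $\nu\in a$, let the label of $(a,\nu)$ be $\langle\nu\rangle$. For each $a\in\mathcal{C}$, fix a bijection $e_a\colon\omega\to\Sk(a)$, and let $p_a(\nu)$ be the number $j$ such that $e_a(j)$ is the label of $(a,\nu)$.

Now let $S\subseteq\mathcal{C}$ be stationary and let $m<\omega$. The sequence $e_a\restriction m$ is the value of a Skolem term at finitely many members of $a$. By pressing down, we may assume that there is $\langle z_j\mid j<m\rangle$ such that $e_a(j)=z_j$ for all $a\in S$ and $j<m$. If $z_j$ is not the label of any pair, then the $j$th fibers are empty and (1) holds for $j$. If $z_j$ is a label of the form $\langle\nu\rangle$, then (2) holds for $j$.

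For each $z_j$ that is a label of the form $\langle t,\lambda,i\rangle$, form the pair $(\lambda,E^\lambda_i)$. For each $z_j$ that is a label of the form $\langle t,\lambda\rangle$ with $\lambda>\omega_1$, form the pair $(\lambda,S^\lambda_{>\omega})$. List these pairs as $(\lambda_k,E_k)$, for $1\leq k\leq r$, with the $\lambda_k$ nondecreasing. Let $\langle a_\alpha\mid\alpha<\omega_1\rangle$ and $\langle\xi_k\mid1\leq k\leq r\rangle$ be given by Lemma~\ref{lem:select}.

We check that (1) holds whenever $z_j$ is a label of length two or three. Suppose that $\alpha\neq\alpha'$ and that $(a_\alpha,\nu)$ and $(a_{\alpha'},\nu)$ both have label $z_j$. If $z_j=\langle t,\lambda\rangle$, then Claim~\ref{claim:first} gives
\[
\sup(a_\alpha\cap\lambda)=t(\nu)=\sup(a_{\alpha'}\cap\lambda),
\]
contrary to Lemma~\ref{lem:select}(1). If $z_j=\langle t,\lambda,i\rangle$, choose $k$ with $(\lambda_k,E_k)=(\lambda,E^\lambda_i)$. By Lemma~\ref{lem:select}(2) and Claim~\ref{claim:gap}, the ordinal $\min(C^\lambda_{t(\nu)}\setminus\xi_k)$ belongs to both $a_\alpha\cap[\xi_k,\lambda)$ and $a_{\alpha'}\cap[\xi_k,\lambda)$, contrary to Lemma~\ref{lem:select}(3).
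\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Theorem~\ref{thm:partitions} with $\theta=\kappa$. Let $S_0\subseteq\mathcal{C}$ be stationary of size $\st(\kappa)$, let $X=\{p_a\mid a\in S_0\}$, and let $\F$ be the cofinite filter on $\kappa$. The graph $G(X^*,\F)$ has at most $\st(\kappa)$ vertices. Fewer than $\kappa$ finite sets cannot cover $\kappa$, so by Lemma~\ref{lem:small} its subgraphs of size less than $\kappa$ are countably chromatic.

Suppose that the whole graph is countably chromatic, and let $c\colon X\to\omega$ be given by Lemma~\ref{lem:decode}. Choose $m<\omega$ and a stationary $S\subseteq S_0$ such that $c(p_a)=m$ for all $a\in S$. Theorem~\ref{thm:partitions} provides $a_0,a_1\in S$ such that $p_{a_0}^{-1}\{j\}\cap p_{a_1}^{-1}\{j\}$ has at most one element for every $j<m$. None of these sets is in $\F^+$, contradicting the choice of $c$.
\end{proof}

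\subsection{Ultrafilters from colorings}

We now turn to arbitrary cardinals. The points of any set $\Gamma$ realize at most $2^{\aleph_0}$ membership patterns in a given countable family of subsets of $\Gamma$. This allows us to use Theorem~\ref{thm:partitions} only for $\theta=2^{\aleph_0}$, however large $\Gamma$ may be.

\begin{thm}\label{thm:ultra}
Suppose that no cardinal ${\leq}2^{\aleph_0}$ is diagonally reflecting. Let $\F$ be a filter on $\Gamma$, let $\chi$ be a sufficiently large regular cardinal, and let $M\preceq H(\chi)$ satisfy $\Gamma\in M$ and ${}^{\omega_1}M\subseteq M$. If $G(M\cap{}^\Gamma\omega,\F)$ is countably chromatic, then there is an ultrafilter $W\supseteq\F$ on $\Gamma$ such that the intersection of any countably many members of $W\cap M$ is in $W$.
\end{thm}

\begin{proof}
Let $X=M\cap{}^\Gamma\omega$ and $\theta=2^{\aleph_0}$. By the closure of $M$, all hereditarily countable sets and all countable subsets of $\theta$ belong to $M$. In particular $X^*\subseteq X$, so we can fix $c\colon X\to\omega$ as in Lemma~\ref{lem:decode}. By elementarity, we can also fix $\langle p_a\mid a\in\mathcal{C}\rangle\in M$ as in Theorem~\ref{thm:partitions}. Then each $p_a$ is in $M$.

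Let $\mathcal{N}$ be the club of countable $N\prec M$ with $\Gamma\in N$. Note that $\mathcal{N}\subseteq M$. For $N\in\mathcal{N}$, let $\delta_N=N\cap\omega_1$, and let $\langle t^N_l\mid l<\omega\rangle$ enumerate the functions from $\Gamma$ to $\omega_1$ that belong to $N$. Since $N\cap\mathcal{P}(\Gamma)$ is a countable member of $M$, there is a function $\tau_N\colon\Gamma\to\theta$ in $M$ such that $\tau_N(\gamma)=\tau_N(\gamma')$ if and only if $\gamma$ and $\gamma'$ belong to the same members of $N\cap\mathcal{P}(\Gamma)$. For $a\in\mathcal{C}$, define $x_{N,a}\in X$ by
\[
x_{N,a}(\gamma)=
\begin{cases}
2l & \text{if $l$ is least with }t^N_l(\gamma)=\delta_N,\\
2p_a(\tau_N(\gamma))+1 & \text{if there is no such }l.
\end{cases}
\]

Fix $N\in\mathcal{N}$. Choose $m_N<\omega$ such that $c(x_{N,a})=m_N$ for stationarily many $a\in\mathcal{C}$. Apply Theorem~\ref{thm:partitions} to this stationary set and $m_N$ to obtain $\langle a^N_\alpha\mid\alpha<\omega_1\rangle$, and put
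\[
A^N_{\alpha,j}=x_{N,a^N_\alpha}^{-1}\{j\}.
\]
The odd numbers below $m_N$ can then be partitioned into sets $D_N$ and $K_N$ such that:
\begin{itemize}
\item for $j\in D_N$, the sets $A^N_{\alpha,j}$, $\alpha<\omega_1$, are pairwise disjoint;
\item for $j\in K_N$, all of the sets $A^N_{\alpha,j}$, $\alpha<\omega_1$, are contained in a single fiber $Z^N_j$ of $\tau_N$.
\end{itemize}
For $j\in D_N$, define $s^N_j\colon\Gamma\to\omega_1$ by letting $s^N_j(\gamma)=\alpha$ if $\gamma\in A^N_{\alpha,j}$, and $s^N_j(\gamma)=0$ if there is no such $\alpha$. Since $M$ is closed under $\omega_1$-sequences, $s^N_j\in M$.

By pressing down, there is a stationary $S\subseteq\mathcal{N}$ on which $m_N$, $D_N$, $K_N$, and $\langle t^N_l\mid l<m_N\rangle$ take constant values $m$, $D$, $K$, and $\langle t_l\mid l<m\rangle$. For $N\in S$, let
\[
S_N=\{N'\in S\mid N\in N'\text{ and }s^N_j\in N'\text{ for all }j\in D\}.
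\]

\begin{claim}\label{claim:link}
If $N\in S$ and $N'\in S_N$, then there is $j\in K$ such that $Z^{N'}_j\subseteq Z^N_j$ and $Z^{N'}_j\in\F^+$.
\end{claim}

\begin{proof}
Since $N\in N'$, we have $N\subseteq N'$ and $\delta_N<\delta_{N'}$. Let $\alpha=\delta_{N'}$. The functions $x_{N,a^N_\alpha}$ and $x_{N',a^{N'}_0}$ both have $c$-value $m$, so there is $j<m$ such that
\[
A=A^N_{\alpha,j}\cap A^{N'}_{0,j}\in\F^+.
\]
Fix $\gamma\in A$. If $j=2l$, then $\delta_N=t_l(\gamma)=\delta_{N'}$, which is false. So $j$ is odd. As $\gamma\in A^{N'}_{0,j}$, this means that no function from $\Gamma$ to $\omega_1$ in $N'$ takes the value $\delta_{N'}$ at $\gamma$. If $j$ were in $D$, then $s^N_j$ would be such a function, because $\gamma\in A^N_{\alpha,j}$. Thus $j\in K$, and $A\subseteq Z^N_j\cap Z^{N'}_j$. In particular $Z^{N'}_j\in\F^+$. Since $N\subseteq N'$, every fiber of $\tau_{N'}$ lies within a fiber of $\tau_N$, and so $Z^{N'}_j\subseteq Z^N_j$.
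\end{proof}

Since $S$ is stationary in $[M]^\omega$, the sets $S_N$ have the finite intersection property. Let $\mathcal{U}$ be an ultrafilter on $S$ containing all of them. As $K$ is finite, for each $N\in S$ there is $j(N)\in K$ that witnesses Claim~\ref{claim:link} for $\mathcal{U}$-almost all $N'$. Fix $j\in K$ such that $S'=\{N\in S\mid j(N)=j\}$ is stationary.

Given finitely many $N_0,\dots,N_q\in S'$, there is a single $N'$ such that
\[
Z^{N'}_j\subseteq Z^{N_0}_j\cap\dots\cap Z^{N_q}_j\quad\text{and}\quad Z^{N'}_j\in\F^+.
\]
So there is an ultrafilter $W$ on $\Gamma$ extending $\F\cup\{Z^N_j\mid N\in S'\}$.

Finally, suppose that $B_n\in W\cap M$ for $n<\omega$. Choose $N\in S'$ containing every $B_n$. The fiber $Z^N_j$ is either contained in $B_n$ or disjoint from it, and the second option is impossible because both sets are in $W$. Therefore $Z^N_j\subseteq\bigcap_{n<\omega}B_n$, and this intersection is in $W$.
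\end{proof}

\begin{cor}\label{cor:filter}
Suppose that no cardinal ${\leq}2^{\aleph_0}$ is diagonally reflecting, and let $\F$ be a filter on $\Gamma$. Then $G({}^\Gamma\omega,\F)$ is countably chromatic if and only if $\F$ extends to a countably complete ultrafilter.
\end{cor}

\begin{proof}
For the forward direction, apply Theorem~\ref{thm:ultra} with $M=H(\chi)$. Conversely, if $W\supseteq\F$ is a countably complete ultrafilter, color $x$ by the unique $n$ such that $x^{-1}\{n\}\in W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Assume (2), and let $G$ be a graph on a set $I$ whose subgraphs of size less than $\kappa$ are countably chromatic. For $s\in\mathcal{P}_\kappa(I)$, fix a proper coloring $f_s\colon s\to\omega$. Let $W$ be a countably complete fine ultrafilter on $\mathcal{P}_\kappa(I)$, and let $f(v)$ be the unique $n$ such that $\{s\mid v\in s\text{ and }f_s(v)=n\}\in W$. Then $f$ is a proper coloring of $G$.

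Now assume (1), and fix a set $I$. Let $\Gamma=\mathcal{P}_\kappa(I)$, and let $\F$ be the filter generated by the sets $\{s\in\Gamma\mid z\subseteq s\}$ for finite $z\subseteq I$. A union of fewer than $\kappa$ finite subsets of $I$ belongs to $\Gamma$, so any fewer than $\kappa$ members of $\F$ have a common point. By Lemma~\ref{lem:small} and (1), $G({}^\Gamma\omega,\F)$ is countably chromatic. By Corollary~\ref{cor:filter}, $\F$ extends to a countably complete ultrafilter, which is fine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose that $\kappa$ is weakly compact and $G$ is a graph on $\kappa$ whose smaller subgraphs are countably chromatic. The proper colorings $f\colon\alpha\to\omega$ of initial segments of $G$ form a $\kappa$-tree, and a cofinal branch yields a proper coloring of $G$.

Conversely, suppose that there is no $\kappa$-counterexample of size $\kappa$. Considering the complete graph on $\omega_1$, we see that $\kappa>\omega_1$. Let $T$ be any $\kappa$-tree on $\kappa$. Since $\kappa^{<\kappa}=\kappa$, there is $M\prec H(\chi)$ of size $\kappa$ with $\kappa,T\in M$, $\kappa\subseteq M$, and ${}^{<\kappa}M\subseteq M$. Let $\F$ be the cofinite filter on $\kappa$. By Lemma~\ref{lem:small} and our assumption, $G(M\cap{}^\kappa\omega,\F)$ is countably chromatic. Let $W$ be the nonprincipal ultrafilter given by Theorem~\ref{thm:ultra}.

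\begin{claim}\label{claim:complete}
If $\nu<\kappa$ and $f\colon\kappa\to\nu$ is in $M$, then $f$ is constant on a set in $W$.
\end{claim}

\begin{proof}
Otherwise $\{B\subseteq\nu\mid f^{-1}[B]\in W\}$ is a nonprincipal ultrafilter on $\nu$. It is countably complete, because $\mathcal{P}(\nu)\subseteq M$. Then there is a measurable cardinal below $\kappa$, contrary to our hypothesis.
\end{proof}

The rest is standard. By the claim, $W$ contains no bounded set. Fix a sequence $\langle b_\gamma\mid\gamma<\kappa\rangle\in M$ with $b_\gamma$ on level $\gamma$ of $T$. For each $\alpha<\kappa$, the claim gives a node on level $\alpha$ that lies below $b_\gamma$ for $W$-almost all $\gamma$. These nodes form a cofinal branch, so $\kappa$ has the tree property.

If $\kappa$ were not a strong limit, there would be $\nu<\kappa$ and an injective sequence $\langle y_\gamma\mid\gamma<\kappa\rangle\in M$ of members of ${}^\nu2$. Define $y\in{}^\nu2$ by letting $y(\xi)$ be the value of $y_\gamma(\xi)$ for $W$-almost all $\gamma$. Then $y\in M$. Let $f(\gamma)$ be the least $\xi$ with $y_\gamma(\xi)\neq y(\xi)$, or $\nu$ if there is none. Then $f\in M$ has no fiber in $W$, contrary to Claim~\ref{claim:complete}. So $\kappa$ is inaccessible, and hence weakly compact.
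\end{proof}

\section{Consistency results}\label{sec:con}

When the continuum is large, colorings can come from generic ultrafilters. The arguments of this section are standard, and we include them to show that the exceptional case in our results does occur.

\begin{lem}\label{lem:centered}
If a $\sigma$-centered poset forces that a graph $G$ is countably chromatic, then $G$ is countably chromatic.
\end{lem}

\begin{proof}
Fix a name for a proper coloring and a partition of the poset into countably many centered sets. For each vertex, choose a condition deciding its color. Assign to the vertex the pair consisting of this color and the centered set containing the condition. Adjacent vertices receive different pairs.
\end{proof}

We write $\Add(\omega,I)$ for the poset adding Cohen reals indexed by $I$. Recall that it is $\sigma$-centered whenever $|I|\leq2^{\aleph_0}$.

\begin{thm}\label{thm:cohen}
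\leavevmode
\begin{enumerate}
\item If $\kappa$ is weakly compact, then $\Add(\omega,\kappa)$ forces that $\kappa=\kappa^{<\kappa}=2^{\aleph_0}$ and that there is no $\kappa$-counterexample of size $\kappa$.
\item If $\kappa$ is measurable, then $\Add(\omega,2^\kappa)$ forces that $G({}^\kappa\omega,\F)$ is countably chromatic, where $\F$ is the cofinite filter on $\kappa$, although $\F$ has no extension to a countably complete ultrafilter.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $g$ be generic. The cardinal arithmetic in $V[g]$ follows by counting nice names. Let $G\in V[g]$ be a graph on $\kappa$ whose smaller subgraphs are countably chromatic. In $V$, take an elementary embedding $j\colon M\to N$ with critical point $\kappa$, where $M$ and $N$ are transitive models of a sufficient fragment of \ZFC, both have size $\kappa$, and $M$ includes $V_\kappa$ and contains a nice name for $G$. The colorings of initial segments of $G$ have names in $V_\kappa$, so they belong to $M[g]$.

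If $h$ is generic over $V[g]$ for $\Add(\omega,j(\kappa)\setminus\kappa)$, then $j$ lifts to $j\colon M[g]\to N[g][h]$. By elementarity, $G=j(G)\restriction\kappa$ is countably chromatic in $N[g][h]$. Since $|j(\kappa)|=\kappa$, the poset adding $h$ is $\sigma$-centered in $V[g]$, and Lemma~\ref{lem:centered} applies.

(2) Let $\mu=2^\kappa$, let $g$ be generic, and let $j\colon V\to M$ be the ultrapower by a normal measure on $\kappa$. After forcing over $V[g]$ with $\Add(\omega,j(\mu)\setminus j[\mu])$, we can lift $j$ to $V[g]$, and $x\mapsto j(x)(\kappa)$ is then a proper coloring of the graph $G({}^\kappa\omega,\F)$ of $V[g]$. Since $|j(\mu)|\leq\mu^\kappa=\mu$, this poset is $\sigma$-centered in $V[g]$, and Lemma~\ref{lem:centered} applies. As $\kappa<2^{\aleph_0}$ in $V[g]$, there is no nonprincipal countably complete ultrafilter on $\kappa$ there.
\end{proof}

In the model of (1), $\kappa$ is not weakly compact and there is no measurable cardinal below it. So the reflection hypothesis cannot be dropped from Theorem~\ref{thm:A} or from Theorem~\ref{thm:C}. By (2), it cannot be dropped from Corollary~\ref{cor:filter}.

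\section{Open questions}\label{sec:q}

Theorem~\ref{thm:cohen} does not decide whether Theorem~\ref{thm:B} needs its hypothesis on the continuum.

\begin{question}
Is it consistent that there is an uncountable cardinal $\kappa$ that is not $\omega_1$-strongly compact and for which there is no $\kappa$-counterexample?
\end{question}

By Theorem~\ref{thm:B} and Lemma~\ref{lem:mahlo}, a model for a positive answer must have a weakly Mahlo cardinal $\lambda\leq2^{\aleph_0}$ at which $\square(\lambda,{<}\mu)$ fails for every $\mu<\lambda$. The proof of Theorem~\ref{thm:cohen}(2) suggests a possible \ZFC{} form of Corollary~\ref{cor:filter}.

\begin{question}
Suppose that $G({}^\Gamma\omega,\F)$ is countably chromatic. Must $\F$ extend to a countably complete filter whose dual ideal is $\omega_1$-saturated?
\end{question}

Our last question asks whether cardinal arithmetic can be removed from the size bound in Theorem~\ref{thm:A}.

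\begin{question}
Is there, in \ZFC, a $\kappa$-counterexample of size exactly $\kappa$ for every regular uncountable $\kappa$ below the first weakly Mahlo cardinal?
\end{question}

\end{document}
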